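\documentclass[a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\def\er{{\mathbb R}}
\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\ve{\varepsilon}
\def\Log{\operatorname{Log}}

\begin{document}

\title{On the correlation inequality for log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60E15, Secondary 52A40, 46B09, 60B20}

\begin{abstract}
We show that the Gaussian correlation inequality holds for every symmetric log-concave measure once the intersection is dilated by an absolute constant. The constant depends neither on the dimension nor on the number of sets. We also prove the stronger form $\mu(K)\mu(L)\le\mu(C(K\cap L))\mu(C(K+L))$. Both follow from the fact that the small ball function of a log-concave vector equals its rate-distortion function, up to a constant factor in the radius.
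\end{abstract}

\maketitle

\section{Introduction and main results}

A common way to bound the supremum of a random process is to split the index set into pieces and then combine the estimates for the pieces. In Latała's work \cite{La} on the spectral norm of weighted Rademacher matrices this is done with the inequality
\begin{equation}
\label{eq:union}
\Ex\max_{k\le N}\|\ve\|_{(k)}\lesssim\max_{k\le N}\Ex\|\ve\|_{(k)}+\max_{k\le N}R_k(\Log N),
\end{equation}
see \cite[Proposition 3.1]{La}. Here $\ve$ is a vector of independent random signs, $\Log x=\log(x\vee e)$, the symbol $\lesssim$ hides an absolute constant, and for bounded sets $T_k\subset\er^n$,
\[
\|x\|_{(k)}=\sup_{t\in T_k}|\langle t,x\rangle|,\qquad
R_k(p)=\sup_{t\in T_k}\bigl(\Ex|\langle t,\ve\rangle|^p\bigr)^{1/p}.
\]
By Zhang's recent comparison of weak and strong moments \cite{Zh}, the analogue of \eqref{eq:union} holds for all log-concave vectors.

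Inequality \eqref{eq:union} is a union bound, and such bounds say nothing once the probabilities of the bad events add up to more than one. For a centered Gaussian measure $\gamma$ much more is true. Royen \cite{Ro} (see also \cite{LM}) proved that
\begin{equation}
\label{eq:royen}
\gamma(K_1\cap\dots\cap K_N)\ge\gamma(K_1)\cdots\gamma(K_N)
\end{equation}
for all symmetric convex sets, extending the Khatri--\v{S}idák inequality for slabs \cite{Kh,Si}. Earlier, Schechtman, Schlumprecht and Zinn \cite{SSZ} had shown that
\[
\gamma(K)\gamma(L)\le\gamma\bigl(\sqrt2(K\cap L)\bigr)\,\gamma\bigl((K+L)/\sqrt2\bigr),
\]
and related bounds are in \cite{Te}. Inequality \eqref{eq:royen} extends to products of Gaussian mixtures \cite{ENT}, but it fails already for the uniform measure on a square. Passing to a Gaussian vector is not a remedy: the examples in \cite[Section 2]{La} show that this may change the norm of a random matrix by an unbounded factor.

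We prove that a dilation by an absolute constant restores \eqref{eq:royen} for every symmetric log-concave measure. Symmetry always refers to the origin.

\begin{thm}
\label{thm:corr}
There is an absolute constant $C$ such that for every symmetric log-concave probability measure $\mu$ on $\er^n$ and all closed symmetric convex sets $K_1,\dots,K_N,K,L\subset\er^n$,
\begin{equation}
\label{eq:corrN}
\mu\bigl(C(K_1\cap\dots\cap K_N)\bigr)\ge\mu(K_1)\cdots\mu(K_N)
\end{equation}
and
\begin{equation}
\label{eq:corr2}
\mu\bigl(C(K\cap L)\bigr)\,\mu\bigl(C(K+L)\bigr)\ge\mu(K)\mu(L).
\end{equation}
\end{thm}

\begin{rem}
The dilation cannot be traded for a constant factor or a constant exponent on the right-hand side (Example \ref{ex:needed}). The best constant in \eqref{eq:corrN} is at least $e$ (Example \ref{ex:meyer}). Our proof gives $C=2\cdot10^5$, and we do not know the optimal value.
\end{rem}

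\begin{rem}
For the uniform measure on a symmetric convex body $B$, inequality \eqref{eq:corr2} reads
\[
|B\cap K|\,|B\cap L|\le|B\cap C(K\cap L)|\,|B\cap C(K+L)|.
\]
This is a local form of the Rogers--Shephard inequality $|K||L|\le|K\cap L||K+L|$ \cite{RS}. The point is that $B$ itself is not dilated.
\end{rem}

Symmetry of the measure may be dropped if one uses the Lévy concentration function
\[
Q_Y(K):=\sup_{x\in\er^n}\Pr(Y\in x+K).
\]
If $Y$ is symmetric and log-concave, then $x\mapsto\Pr(Y\in x+K)$ is even and log-concave for symmetric convex $K$, so $Q_Y(K)=\Pr(Y\in K)$. Hence both parts of Theorem \ref{thm:corr} are contained in the next result.

\begin{thm}
\label{thm:chain}
Let $Y$ be a log-concave vector in $\er^n$, let $K_1,\dots,K_N$ be closed symmetric convex sets, and put $L_i=K_1\cap\dots\cap K_i$. Then, with an absolute constant $C$,
\[
\prod_{i=1}^NQ_Y(K_i)\le Q_Y(CL_N)\prod_{i=2}^NQ_Y\bigl(C(K_i+L_{i-1})\bigr).
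\]
\end{thm}

The reason is that $\log(1/Q_Y(K))$ is essentially an entropy. We write $D(\cdot|\cdot)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information. We have $D(\nu|\mu)\ge\log(1/\mu(A))$ whenever $\nu(A)=1$. Therefore, if $U$ has law $\mu$ and, given $W=w$, lies a.s.\ in a set $A_w$, then
\begin{equation}
\label{eq:lowerinfo}
I(U;W)\ge\Ex\log\frac1{\mu(A_W)}.
\end{equation}
In particular, every $W$ with $Y-W\in K$ a.s.\ satisfies $I(Y;W)\ge\log(1/Q_Y(K))$.

Our main estimate reverses this bound. It also covers every vector dominated by $Y$ in the convex order. We write $X\prec Y$ if $X$ is integrable and $\Ex\varphi(X)\le\Ex\varphi(Y)$ for all convex $\varphi\colon\er^n\to\er$.

\begin{thm}
\label{thm:entropy}
Let $Y$ be a log-concave vector in $\er^n$, let $K$ be a closed symmetric convex set with $Q_Y(K)>0$, and let $X\prec Y$. Then there is a random vector $W$, possibly on a larger probability space, such that
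\[
X-W\in C_0K\ \text{ a.s.}\qquad\text{and}\qquad I(X;W)\le\log\frac1{Q_Y(K)},
\]
where $C_0=10^5$.
\end{thm}

For Gaussian measures, the links between small balls, randomly centered balls and coding were developed in \cite{DFMS,DL}. There the Cameron--Martin formula is available, and a constant appears in front of the logarithm. For \eqref{eq:corr2} it is essential that this constant equals one. For very small $K$, Theorem \ref{thm:entropy} corresponds to the fact that the entropy of a log-concave density $f$ exceeds $\log(1/\|f\|_\infty)$ by at most $n$, see \cite{BM}. In that regime a dilation absorbs any error of order $n$. For general $K$ it does not, and this is the difficulty.

Let us outline the proof. We want to bound the mean of the convex function
\[
\psi(y)=-\log\mu(y/8+8K),
\]
where $\mu$ is the law of $Y$. This mean controls the cost of decomposing $\mu$ into pieces supported on translates of $256K$. We compare each piece with the restriction of $\mu$ to $K$. The Prékopa--Leindler inequality allows us to replace $\psi$ on a piece by its affine minorants. These we estimate with the logarithmic Brunn--Minkowski inequality, recently proved in \cite{OAI}. It interpolates the radii $1$ and $256$ geometrically, whereas arithmetic interpolation would give no gain. The result is a bound for $\Ex\psi(Y)$ by half of itself and explicit terms. The theorem of \cite{OAI} is the only nonclassical result used in the proof.

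We now derive Theorem \ref{thm:chain} and another consequence of Theorem \ref{thm:entropy}.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
We may assume that $Q_Y(K_i)>0$ for all $i$. Put $C=2C_0$. Let $W_i$ be given by Theorem \ref{thm:entropy} for $X=Y$ and $K=K_i$, and take $W_1,\dots,W_N$ conditionally independent given $Y$. Write $W_{<i}=(W_1,\dots,W_{i-1})$. By the chain rule,
\[
I(Y;W_i)=I\bigl((Y,W_{<i});W_i\bigr)=I(W_i;W_{<i})+I(Y;W_i\mid W_{<i}).
\]
Summing over $i$ we get
\begin{equation}
\label{eq:chainrule}
\sum_{i=1}^N\log\frac1{Q_Y(K_i)}\ge I\bigl(Y;(W_1,\dots,W_N)\bigr)+\sum_{i=2}^NI(W_i;W_{<i}).
\end{equation}
Given $W_{<i}=w$, the vector $Y$ lies in $\bigcap_{j<i}(w_j+C_0K_j)$, and hence in a translate $y_w+CL_{i-1}$. For $i=N+1$, this and \eqref{eq:lowerinfo} show that the first term on the right of \eqref{eq:chainrule} is at least $\log(1/Q_Y(CL_N))$.

For $2\le i\le N$ it follows that, given $W_{<i}=w$, the vector $W_i$ lies in $A_w=y_w+CL_{i-1}+C_0K_i$. The unconditional probability of this event satisfies
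\[
\Pr(W_i\in A_w)\le\Pr(Y\in A_w+C_0K_i)\le Q_Y\bigl(C(K_i+L_{i-1})\bigr).
\]
We apply \eqref{eq:lowerinfo} to the remaining terms of \eqref{eq:chainrule} and exponentiate.
\end{proof}

\begin{cor}
\label{cor:peaked}
Let $Y$ be log-concave, let $X\prec Y$ have law $\nu$, and let $X'$ be an independent copy of $X$. Then for every closed symmetric convex set $K$ and $C=2C_0$,
\begin{equation}
\label{eq:typical}
Q_X(CK)\ge\Pr(X-X'\in CK)\ge\exp\bigl(\Ex\log\nu(X+CK)\bigr)\ge Q_Y(K).
\end{equation}
In particular, if $X$ and $Y$ are both symmetric and log-concave, then for every seminorm,
\[
\Pr(\|X\|\le Cu)\ge\Pr(\|Y\|\le u)\qquad\text{for all }u\ge0.
\]
\end{cor}

\begin{proof}
The first inequality follows by conditioning on $X'$, and the second is Jensen's. For the third, take $W$ from Theorem \ref{thm:entropy}, apply \eqref{eq:lowerinfo} with $A_w=w+C_0K$, and note that $W+C_0K\subset X+CK$.
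\end{proof}

For $X=Y$ the corollary says that a ball centered at a random point is, in geometric mean and after a bounded dilation, as heavy as the heaviest ball. Its last part shows that for symmetric log-concave vectors the convex order implies the peakedness order (see \cite{Ka}) up to a constant.

The same tools give an upper bound for small ball probabilities in terms of weak moments, such as the parameter $R_A(p)$ of \cite{La}. Bounds of this type are due to Latała and Oleszkiewicz \cite{LO} and Klartag and Vershynin \cite{KV} for Gaussian vectors, and to Paouris \cite{Pa} for Euclidean norms of log-concave vectors.

\begin{thm}
\label{thm:small}
There is an absolute constant $c>0$ with the following property. Let $Y$ be a symmetric log-concave vector in $(\er^n,\|\cdot\|)$ with $M=\Ex\|Y\|>0$, and let $p\ge2$ satisfy
\[
\sigma_p:=\sup_{\|t\|_*\le1}\bigl(\Ex|\langle t,Y\rangle|^p\bigr)^{1/p}\le cM.
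\]
Then $\Pr(\|Y\|\le uM)\le u^{p/7}$ for $0<u\le1/16$.
\end{thm}

\textbf{Organization of the paper.} Section \ref{sec:examples} contains examples, including an application to Rademacher processes and matrices. In Section \ref{sec:tools} we prove two interpolation lemmas. In Section \ref{sec:error} we use them to obtain the main estimate with an error term. In Section \ref{sec:final} we remove this term and prove Theorems \ref{thm:entropy} and \ref{thm:small}.

\section{Examples}
\label{sec:examples}

The first two examples concern the uniform measure $\mu$ on the unit ball $B_1^n$ of $\ell_1^n$.

\begin{example}
\label{ex:needed}
There are symmetric convex sets $K,L\subset\er^n$, $n=2m$, such that $\mu(K)=\mu(L)$ tends to a positive limit as $m\to\infty$, while $\mu(K\cap L)\le e^{-4\sqrt m}$.
\end{example}

For $m>4$ take
\[
K=\Bigl\{x\colon\sum_{i\le m}|x_i|\le\frac12-\frac1{\sqrt m}\Bigr\},\qquad
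L=\Bigl\{x\colon\sum_{i>m}|x_i|\le\frac12-\frac1{\sqrt m}\Bigr\}.
\]
Each sum has the $\mathrm{Beta}(m,m+1)$ law, which is asymptotically normal with mean $1/2$ and variance $1/(8m)$. On the other hand, $K\cap L\subset(1-2/\sqrt m)B_1^n$.

\begin{example}
\label{ex:meyer}
The constant in \eqref{eq:corrN} is at least $e$.
\end{example}

Let $K_i=\{x\colon|x_i|\le\delta\}$ for $i\le n$ and let $\delta\to0$. Then $\mu(K_i)=(1+o(1))n\delta$ and $\mu(C\bigcap_iK_i)=n!(C\delta)^n$. Hence $C\ge n/(n!)^{1/n}$, which tends to $e$. For the uniform measure on an arbitrary symmetric convex body $B$, the same slabs give $|B|^{n-1}\ge C^{-n}\prod_i|B\cap e_i^\perp|$. Up to the value of the constant this is Meyer's inequality \cite{Me}.

\begin{example}
Let $Y$ be symmetric and log-concave, and suppose that $\Pr(\|Y\|_{(k)}>1)\le\delta_k\le1/2$ for $k\le N$. Then
\begin{equation}
\label{eq:local}
\Pr\Bigl(\max_{k\le N}\|Y\|_{(k)}\le C\Bigr)\ge\exp\Bigl(-2\sum_{k\le N}\delta_k\Bigr).
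\end{equation}
\end{example}

This follows from \eqref{eq:corrN}, since $1-\delta\ge e^{-2\delta}$ on $[0,1/2]$. In contrast with the Lovász local lemma, nothing is assumed about the dependence between the events.

\medskip

The last example is a Spencer-type counterpart of \eqref{eq:union}, in which $\Log N$ is replaced by $\Log(N/n)$.

\begin{example}
\label{ex:signs}
For any bounded sets $T_1,\dots,T_N\subset\er^n$ there is $\eta\in\{-1,0,1\}^n$ with at least $n/4$ nonzero coordinates such that
\[
\|\eta\|_{(k)}\lesssim\Ex\|\ve\|_{(k)}+R_k(\Log(N/n))\qquad\text{for all }k\le N.
\]
\end{example}

Let $Y$ be uniform on $[-2,2]^n$, so that $\ve\prec Y\prec2\ve$. Put $p=\Log(40N/n)$ and $m_k=(\Ex\|\ve\|_{(k)}^p)^{1/p}$. By \cite{DMS} and the regular growth of moments of Rademacher sums,
\[
m_k\lesssim\Ex\|\ve\|_{(k)}+R_k(\Log(N/n)).
\]
Chebyshev's inequality gives $\Pr(\|Y\|_{(k)}>2em_k)\le e^{-p}$. By \eqref{eq:local} and \eqref{eq:typical},
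\[
\Pr\bigl(\|\ve-\ve'\|_{(k)}\le2eC^2m_k\text{ for all }k\bigr)\ge\exp(-2Ne^{-p})\ge e^{-n/20}.
\]
The vector $(\ve-\ve')/2$ has fewer than $n/4$ nonzero coordinates with probability at most $e^{-n/8}$, so one of its values is the required $\eta$.

\medskip

For instance, let $A_1,\dots,A_N$ be weight matrices supported on a common set of $n\ge N$ entries. Then one can sign at least a quarter of these entries, and put zeros elsewhere, so that for all $k$ simultaneously the spectral norm of the signed matrix $A_k$ is at most a constant times its Rademacher mean. Using \eqref{eq:royen} in this argument would give Gaussian means instead. For the adjacency matrix of a $d$-regular graph of large girth, the Rademacher mean is of order $\sqrt d$ \cite[Example 2.3]{La}, while the Gaussian mean is of order $\sqrt d+\sqrt{\log n}$.

\section{Tools}
\label{sec:tools}

A log-concave measure has finite moments and a bounded log-concave density on the affine hull of its support \cite{Bo}. The Prékopa--Leindler inequality states that if $0<s<1$ and nonnegative measurable functions satisfy $H((1-s)x+sy)\ge H_0(x)^{1-s}H_1(y)^s$ for all $x,y$, then $\int H\ge(\int H_0)^{1-s}(\int H_1)^s$.

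We need two standard properties of relative entropy. If $\nu(B)=1$ and $\varphi\in L_1(\nu)$, then
\begin{equation}
\label{eq:gibbs}
\int\varphi\,d\nu\le D(\nu|\mu)+\log\int_Be^{\varphi}\,d\mu.
\end{equation}
If $U$ has law $\nu$ and conditional laws $\nu_w$ given $W=w$, then for every probability measure $\mu$,
\begin{equation}
\label{eq:comp}
\Ex D(\nu_W|\mu)=I(U;W)+D(\nu|\mu).
\end{equation}

\subsection{Geometric interpolation of radii}

We denote the support function of a convex body $K$ by $h_K$. The following logarithmic Brunn--Minkowski inequality was conjectured in \cite{BLYZ}. It is \cite[Theorem 1.1]{OAI}; that preprint is accompanied by a Lean formalization of this statement.

\begin{thm}
\label{thm:logBM}
Let $D_0,D_1\subset\er^d$ be symmetric convex bodies and let $0\le s\le1$. Then the set
\[
D_s=\bigl\{x\colon\langle x,\theta\rangle\le h_{D_0}(\theta)^{1-s}h_{D_1}(\theta)^s\text{ for all }\theta\in S^{d-1}\bigr\}
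\]
satisfies $|D_s|\ge|D_0|^{1-s}|D_1|^s$.
\end{thm}

Our sets will not be centered at the origin. We recover the symmetry by looking at two independent points with a given midpoint.

\begin{lem}
\label{lem:geom}
Let $f$ be a bounded log-concave function on $\er^n$, let $K$ be a symmetric convex body, and set
\[
F(u,r)=\int_{rK}f(u+v)f(u-v)\,dv.
\]
Then for $u_0,u_1\in\er^n$, $r>0$ and $0<s<1$,
\[
F\bigl((1-s)u_0+su_1,r^s\bigr)\ge F(u_0,1)^{1-s}F(u_1,r)^s.
\]
\end{lem}

\begin{proof}
We may assume that the right-hand side is positive. Put $u_s=(1-s)u_0+su_1$. We use the usual lifting of functions to bodies. For a positive integer $m$ let
\[
A(u)=\Bigl\{(v,w)\in\er^n\times\er^m\colon\|w\|_2<1+\frac1m\log\bigl(f(u+v)f(u-v)\bigr)\Bigr\}.
\]
These sets are symmetric and convex, and $(1-s)A(u_0)+sA(u_1)\subset A(u_s)$. Since $(1+x/m)_+^m\le e^x$, dominated convergence gives
\begin{equation}
\label{eq:lift}
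\lim_{m\to\infty}\frac{|A(u)\cap(\lambda K\times\er^m)|}{|B_2^m|}=F(u,\lambda)\qquad\text{for }\lambda>0.
\end{equation}
Let $D_0$ and $D_1$ be the closures of $A(u_0)\cap(K\times\er^m)$ and $A(u_1)\cap(rK\times\er^m)$. For large $m$ they are symmetric convex bodies.

By the inequality between the geometric and arithmetic means, $D_s\subset(1-s)D_0+sD_1\subset\overline{A(u_s)}$. Directions of the form $\theta=(t,0)$ show that $D_s\subset r^sK\times\er^m$. The boundary of a convex set is null, so Theorem \ref{thm:logBM} and \eqref{eq:lift} give the assertion.
\end{proof}

If $f^2$ is the density of a symmetric log-concave measure $\mu$ and $u_0=u_1=0$, we recover Saroglou's observation \cite{Sa} that Theorem \ref{thm:logBM} implies the (B)-property:
\begin{equation}
\label{eq:B}
\tau\mapsto\log\mu(e^\tau K)\quad\text{is concave}.
\end{equation}

\subsection{Reduction to affine functions}

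Fix affine functions $\ell_1,\dots,\ell_N$ on $\er^n$ with gradients $t_1,\dots,t_N$, and a probability vector $\pi$ with positive entries. For $a\ge0$ and a probability measure $\nu$ with finite first moment put
\[
\Phi_a(\nu)=\sup\bigl\{\Ex\ell_J(Z)-aI(J;Z)\colon J\sim\pi,\ Z\sim\nu\bigr\}.
\]
Since $I(J;Z)\le\log N$, we have $\Phi_a(\nu)\to\Phi_0(\nu)$ as $a\to0$. This is the value of an entropic transport problem; see \cite{Liu} for its relation to suprema of Gaussian processes.

The idea of using log-concavity to compare the increments of such values under two measures is due to Zhang \cite{Zh}, who works with information constraints and displacement convexity. We need a version in which both measures may be far from $\mu$, and their entropies are compensated by the measure of an intermediate set.

\begin{lem}
\label{lem:affine}
Let $\mu$ have a log-concave density, and let $K$ be a symmetric convex body with $\mu(K)>0$. Let $\nu$ be a probability measure on a closed convex set $B$, with finite first moment and $D(\nu|\mu)<\infty$. Then for $a>0$,
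\[
\Phi_0(\nu)\le\Phi_a(\nu)+4\sum_j\pi_jh_K(t_j)+a\Theta,
\]
where
\[
\Theta=D(\nu|\mu)-2\log\mu(K)+3\log\mu\bigl(\tfrac23K+\tfrac13B\bigr).
\]
\end{lem}

\begin{proof}
For $\alpha>0$ and $b$ in the hyperplane $\{b\in\er^N\colon\sum_j\pi_jb_j=0\}$ define
\[
g_{\alpha,b}(y)=\alpha\log\sum_j\pi_j\exp\frac{\ell_j(y)-b_j}{\alpha}.
\]
As the perspective of a convex function, this is jointly convex in $(\alpha,b,y)$.

We claim that for every $\alpha>0$ and every probability measure $\xi$ with finite first moment there is $b$ such that
\begin{equation}
\label{eq:dual}
\int g_{\alpha,b}\,d\xi\le\Phi_\alpha(\xi).
\end{equation}
The left-hand side is differentiable in $b$. It tends to infinity as $b\to\infty$ in the hyperplane, because $g_{\alpha,b}\ge\ell_j-b_j+\alpha\log\pi_j$ for all $j$. Take a minimizer $b$ and put
\[
w_j=\pi_j\exp\frac{\ell_j-b_j-g_{\alpha,b}}{\alpha}.
\]
These functions add up to one, so the Lagrange condition gives $\int w_j\,d\xi=\pi_j$. Let $Z\sim\xi$ and $\Pr(J=j\mid Z)=w_j(Z)$. Then $J\sim\pi$ and $\alpha I(J;Z)=\Ex\ell_J(Z)-\int g_{\alpha,b}\,d\xi$, which proves \eqref{eq:dual}.

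Let $\rho=\mu(\,\cdot\mid K)$ and $S=\frac23K+\frac13B$. Fix $\alpha>0$. Choose $b'$ as in \eqref{eq:dual} for the pair $(\alpha/2,\rho)$, choose $b''$ for the pair $(2\alpha,\nu)$, and put $b=\frac23b'+\frac13b''$. Since $\alpha=\frac23\cdot\frac\alpha2+\frac13\cdot2\alpha$, the Prékopa--Leindler inequality gives for every $j$,
\[
\int_Se^{(\ell_j-g_{\alpha,b})/\alpha}d\mu\ge
\Bigl(\int_Ke^{(\ell_j-g_{\alpha/2,b'})/\alpha}d\mu\Bigr)^{2/3}
\Bigl(\int_Be^{(\ell_j-g_{2\alpha,b''})/\alpha}d\mu\Bigr)^{1/3}.
\]
We take logarithms, average with the weights $\pi_j$, and estimate the three terms.

By $\sum_j\pi_jb_j=0$ and Jensen's inequality,
\[
\sum_j\pi_j\log\int_Se^{(\ell_j-g_{\alpha,b})/\alpha}d\mu
\le\log\int_S\sum_j\pi_je^{(\ell_j-b_j-g_{\alpha,b})/\alpha}d\mu=\log\mu(S).
\]
For any coupling of $J\sim\pi$ and $Z\sim\nu$, we apply \eqref{eq:gibbs} to the conditional laws of $Z$ and use \eqref{eq:comp} to get
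\[
\alpha\sum_j\pi_j\log\int_Be^{(\ell_j-g_{2\alpha,b''})/\alpha}d\mu
\ge\Ex\ell_J(Z)-\alpha I(J;Z)-\alpha D(\nu|\mu)-\int g_{2\alpha,b''}\,d\nu.
\]
Hence the left-hand side is at least $\Phi_\alpha(\nu)-\Phi_{2\alpha}(\nu)-\alpha D(\nu|\mu)$. In the same way, the corresponding expression for $K$ is at least $\Phi_\alpha(\rho)-\Phi_{\alpha/2}(\rho)+\alpha\log\mu(K)$. Together these bounds yield
\[
\Phi_\alpha(\nu)-\Phi_{2\alpha}(\nu)\le2\bigl(\Phi_{\alpha/2}(\rho)-\Phi_\alpha(\rho)\bigr)+\alpha\Theta.
\]
Summing over $\alpha=a/2,a/4,\dots$ we obtain
\[
\Phi_0(\nu)-\Phi_a(\nu)\le2\bigl(\Phi_0(\rho)-\Phi_{a/2}(\rho)\bigr)+a\Theta.
\]
Finally, $\Phi_0(\rho)\le\sum_j\pi_j(\ell_j(0)+h_K(t_j))$, while the independent coupling shows that $\Phi_{a/2}(\rho)\ge\sum_j\pi_j(\ell_j(0)-h_K(t_j))$.
\end{proof}

\section{A bound with an error term}
\label{sec:error}

In this section $Y$ has law $\mu$ with a log-concave density $f$, and $K$ is a symmetric convex body with $\mu(K)>0$. We put
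\[
p=-\log\mu(K),\qquad q=-\log Q_Y(256K),
\]
so that $0\le q\le p$, and
\[
\varphi(y)=-\log\mu(y/8+7K),\qquad\psi(y)=-\log\mu(y/8+8K).
\]
Both functions are convex and lower semicontinuous, with values in $[0,\infty]$.

\begin{prop}
\label{prop:error}
We have $\Ex\psi(Y)\le p+4(p-q)$.
\end{prop}

We first estimate affine functions on a single piece of the measure, and then $\psi$ itself.

\begin{lem}
\label{lem:piece1}
Let $\nu$ be a probability measure on a translate $B=x+256K$, and let $\ell\le\varphi$ be affine. Then
\[
\int\ell\,d\nu\le\frac14D(\nu|\mu)+\frac74p-q.
\]
\end{lem}

\begin{proof}
By \eqref{eq:gibbs} it suffices to show that
\begin{equation}
\label{eq:gain}
\mu(K)^{7/4}\Bigl(\int_Be^{4\ell}\,d\mu\Bigr)^{1/4}\le Q_Y(256K).
\end{equation}
Let $F$ be as in Lemma \ref{lem:geom}. The substitution $y=u+v$, $y'=u-v$ gives
\[
\mu(K)^2\le2^n\int_KF(u,1)\,du,\qquad
\Bigl(\int_Be^{4\ell}\,d\mu\Bigr)^2\le2^n\int_Be^{8\ell(u)}F(u,256)\,du.
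\]
Take $u_0\in K$, $u_1\in B$ and $u=(7u_0+u_1)/8$. Then $u\in x/8+33K$ and $u+6K\subset u_1/8+7K$. Since $\ell\le\varphi$ and $256^{1/8}=2$, Lemma \ref{lem:geom} yields
\[
F(u_0,1)^{7/8}\bigl(e^{8\ell(u_1)}F(u_1,256)\bigr)^{1/8}\le\frac{F(u,2)}{\mu(u+6K)}.
\]
If the denominator vanishes, then so does the numerator, and we read the ratio as zero.

By the Prékopa--Leindler inequality, the left-hand side of \eqref{eq:gain} is at most
\[
2^n\int_{x/8+33K}\frac{F(u,2)}{\mu(u+6K)}\,du
=\iint\frac{\mathbf 1\{u\in x/8+33K,\ v\in2K\}}{\mu(u+6K)}\,d\mu(y')\,d\mu(y),
\]
where on the right $u=(y+y')/2$ and $v=(y-y')/2$. On the domain of integration we have $y\in x/8+35K$ and $y'\in y+4K\subset u+6K$. Thus the inner integral is at most one, and the double integral is at most $\mu(x/8+35K)\le Q_Y(256K)$.
\end{proof}

\begin{lem}
\label{lem:piece2}
For every probability measure $\nu$ on a translate $B=x+256K$,
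\[
\int\psi\,d\nu\le\frac12D(\nu|\mu)+\frac94p-\frac74q.
\]
\end{lem}

\begin{proof}
We may assume that $D(\nu|\mu)<\infty$. The function $\psi$ is an increasing limit of nonnegative maxima of finitely many affine functions. So it is enough to estimate $\int\max_j\ell_j\,d\nu$ for affine $\ell_1,\dots,\ell_N\le\psi$. Let $\pi$ be the law under $\nu$ of the first maximizing index, and discard the indices with $\pi_j=0$. Then $\int\max_j\ell_j\,d\nu=\Phi_0(\nu)$.

The set $\frac23K+\frac13B$ lies in a translate of $256K$. Hence Lemma \ref{lem:affine} with $a=1/4$ gives
\begin{equation}
\label{eq:step1}
\Phi_0(\nu)\le\Phi_{1/4}(\nu)+4\sum_j\pi_jh_K(t_j)+\frac14\bigl(D(\nu|\mu)+2p-3q\bigr).
\end{equation}
For $w\in4K$ we have $y/8+7K\subset(y+w)/8+8K$, so $\ell_j(y+w)\le\psi(y+w)\le\varphi(y)$. This means that $\ell_j+4h_K(t_j)\le\varphi$.

Take any coupling of $J\sim\pi$ and $Z\sim\nu$, and apply Lemma \ref{lem:piece1} to these affine functions and the conditional laws of $Z$. By \eqref{eq:comp},
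\[
\Ex\ell_J(Z)+4\sum_j\pi_jh_K(t_j)\le\frac14\bigl(I(J;Z)+D(\nu|\mu)\bigr)+\frac74p-q.
\]
Therefore the first two terms on the right of \eqref{eq:step1} add up to at most $\frac14D(\nu|\mu)+\frac74p-q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:error}]
We first check that $H:=\Ex\psi(Y)$ is finite. Log-concavity gives
\[
\psi(y)\le\frac78p-\frac18\log\mu(y+K).
\]
Partition $\er^n$ into a grid of cubes so small that each cube is contained in $y+K$ for each of its points $y$. Then $-\Ex\log\mu(Y+K)$ is at most the Shannon entropy of this partition under $\mu$. This entropy is finite because $Y$ has finite moments.

Given $Y=y$, draw $V$ from $\mu(\,\cdot\mid y/8+8K)$. This conditional law has entropy $\psi(y)$ relative to $\mu$, so $I(Y;V)\le H$ by \eqref{eq:comp}. Let $\nu_v$ be the law of $Y$ given $V=v$. It is supported on $8v+64K$, and $\Ex D(\nu_V|\mu)=I(Y;V)$. Averaging Lemma \ref{lem:piece2} over $V$ we get
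\[
H=\Ex\int\psi\,d\nu_V\le\frac12H+\frac94p-\frac74q.
\]
Hence $H\le p+\frac72(p-q)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:entropy} and \ref{thm:small}}
\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Suppose first that the law $\mu$ of $Y$ has a density and that $K$ is a symmetric convex body. Put $p(r)=-\log Q_Y(rK)$ for $r>0$. The function $(x,r)\mapsto\mu(x+rK)$ is log-concave, so $p$ is convex and nonincreasing. In particular,
\[
p(2)-p(512)\le510\bigl(p(1)-p(2)\bigr).
\]
The supremum defining $Q_Y(2K)$ is attained. After translating $X$ and $Y$ by the same vector we may assume that $\mu(2K)=Q_Y(2K)$. Proposition \ref{prop:error}, applied to $2K$, gives
\begin{equation}
\label{eq:witherror}
-\Ex\log\mu(Y/8+16K)\le p(2)+2040\bigl(p(1)-p(2)\bigr).
\end{equation}

We remove the large coefficient by contracting towards the origin. Let $\delta=2^{-11}$ and
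\[
\chi(y)=-\log\mu(2^{-14}y+3K).
\]
The set $2^{-14}y+3K$ contains $\delta(y/8+16K)+(1-\delta)2K$. By log-concavity and \eqref{eq:witherror},
\[
\Ex\chi(Y)\le p(2)+2040\,\delta\bigl(p(1)-p(2)\bigr)\le p(1).
\]
The function $\chi$ is an increasing limit of finite nonnegative convex functions, so also $\Ex\chi(X)\le p(1)$.

Given $X=x$, draw $V$ from $\mu(\,\cdot\mid2^{-14}x+3K)$, and put $W=2^{14}V$. Then $X-W\in3\cdot2^{14}K$, and \eqref{eq:comp} yields
\[
I(X;W)\le\Ex\chi(X)\le\log\frac1{Q_Y(K)}.
\]

We turn to the general case. After a translation, the affine hull of the support of $Y$ is a linear subspace $E$. Since $X\prec Y$, we have $X\in E$ a.s. Put $K'=2(K\cap E)$. Every set $(x+K)\cap E$ is contained in a translate of $K'$, so $Q_Y(K')\ge Q_Y(K)>0$. In particular, $K'$ has nonempty interior in $E$.

As $K'$ is closed, convex and symmetric, we can write $K'=K''+E_0$, where $E_0$ is a subspace of $E$ and $K''$ is a symmetric convex body in $E_1=E\cap E_0^\perp$. If $E_1=\{0\}$, take $W=0$. Otherwise let $P$ be the orthogonal projection onto $E_1$. Then $PX\prec PY$, the vector $PY$ has a log-concave density on $E_1$, and $Q_{PY}(K'')=Q_Y(K')$. Construct $W$ from $PX$ as in the first part. Then
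\[
I(X;W)=I(PX;W)\le\log\frac1{Q_Y(K)}
\]
and $X-W\in3\cdot2^{14}K''+E_0\subset3\cdot2^{15}K\subset C_0K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Restricting to the span of the support, we may assume that the law $\mu$ of $Y$ has a density. By Borell's lemma there is an absolute constant $C_1\ge1$ such that
\[
\bigl(\Ex|\langle t,Y\rangle|^k\bigr)^{1/k}\le C_1\frac kp\,\sigma_p\qquad\text{for }k\ge p,\ \|t\|_*\le1.
\]
Put $a=2eC_1\sigma_p/p$. For $\|t\|_*\le1$ we get
\[
\Ex e^{\langle t,Y\rangle/a}\le\sum_{k\le p}\frac{p^k}{k!}+\sum_{k>p}2^{-k}\le e^{2p}.
\]

Let $\kappa(u)=-\log\Pr(\|Y\|\le uM)$. We claim that $\kappa(1/16)\ge p$. Suppose otherwise. Take $t_1,\dots,t_N$ in the dual unit ball, put $\ell_j=\langle t_j,\cdot\rangle$, and let $\pi$ be the law of the first index maximizing $\ell_j(Y)$. By \eqref{eq:gibbs} and \eqref{eq:comp}, $\Phi_a(\mu)\le2ap$. Lemma \ref{lem:affine} with $\nu=\mu$, $B=\er^n$ and $K=\{x\colon\|x\|\le M/16\}$ gives
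\[
\Ex\max_j\langle t_j,Y\rangle\le\frac M4+4ap.
\]
Taking the supremum over finite families we get $M\le M/4+8eC_1\sigma_p$. This is impossible for $c=1/(16eC_1)$, and the claim follows.

By Markov's inequality, $\kappa(2)\le\log2\le p/2$. By \eqref{eq:B}, $\kappa$ is a convex function of $\log u$. Hence for $u\le1/16$,
\[
\kappa(u)\ge p+\frac{p}{2\log32}\log\frac1{16u}\ge\frac p7\log\frac1u.
\qedhere
\]
\end{proof}

\end{document}
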